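\documentclass{amsart}
\usepackage{amscd,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{MainAgain}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\Lc}{\mathcal L}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\g}{\mathfrak g}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
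\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator*{\holim}{holim}

\newcommand{\MainText}{Let $Y$ be a finite $G$-complex.
\begin{enumerate}
\item If $Y$ is balanced at $p$, then the natural maps
\[
\wh Y^{hG}\longrightarrow \wh Y^{hN}\longleftarrow \bigl(\wh{Y^T}\bigr)^{hW}
\]
are equivalences.
\item If $Y$ is simply connected and balanced at every prime, then
$Y^{hG}\to Y^{hN}$ is an equivalence.
\end{enumerate}}

\begin{document}

\title[A nonabelian splitting principle]{A nonabelian splitting principle from decomposition spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the poset of Levi subgroups of a compact connected Lie group $G$ to study homotopy fixed points. For a large class of simply connected finite $G$-complexes $Y$, including all invariant semialgebraic sets of tuples in the Lie algebra, we prove that $Y^{hG}\simeq Y^{hN}$, where $N$ is the normalizer of a maximal torus $T$. After $p$-completion, both agree with the homotopy fixed points of the Weyl group on $Y^T$. This solves section problems over bases of arbitrary dimension. For example, every complex vector bundle of rank $n$ has an endomorphism with at least $r$ distinct eigenvalues at each point if and only if the digit sum of $n$ in every prime base is at least $r$. We also find the exact bound for Hermitian endomorphisms, and we classify the refinement-closed conditions on joint eigenspaces that ten or more commuting Hermitian endomorphisms can satisfy on every bundle.
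\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{Levi subgroup} of a compact connected Lie group $G$ is the centralizer of a torus in~$G$. The Levi subgroups other than $G$ form a topological poset under inclusion, and we call its nerve $\Lc_G$ the \emph{decomposition space} of~$G$. A Levi subgroup of $U(n)$ consists of the elements that preserve each summand of an orthogonal decomposition of~$\C^n$. Thus $\Lc_{U(n)}$ is the complex $\Lc_n$ of proper orthogonal decompositions.

Arone \cite{Aro02} found $\Lc_n$ in the derivatives of the functor $V\mapsto BU(V)$, and showed that the action of $U(n)$ on it closely parallels the action of $\Sigma_n$ on the partition complex. Fixed points of $p$-toral subgroups on $\Lc_n$ were studied in \cite{BJL} and \cite{AL20}. The aim there was to compare the Bredon homology of $\Lc_n$ with that of a point, as is done for the partition complex in \cite{ADL16}, with coefficients in a Mackey functor. In this paper we make the comparison with nonabelian coefficients, for which there are no transfers. The parallel between $U(n)$ and $\Sigma_n$ then becomes an equivalence of homotopy fixed point spaces, and it extends to every $G$ and its Weyl group.

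The underlying problem is the following. Given a $G$-space $Y$, a \emph{$Y$-section} of a principal $G$-bundle is a section of the associated bundle with fiber~$Y$. When does every principal $G$-bundle have one? This asks whether $Y^{hG}$ is nonempty, and in general there are infinitely many obstructions. For $p$-toral groups, the Sullivan conjecture computes homotopy fixed points after $p$-completion. For other groups, the work of Jackowski, McClure and Oliver \cite{JMO} leads to a homotopy limit over $p$-stubborn subgroups. We show that for many $Y$ only the Weyl group remains.

To state the results, fix a maximal torus $T\subseteq G$, with normalizer $N$ and Weyl group~$W$. Write $\wh Y$ for the Bousfield--Kan $p$-completion of~$Y$. A group is \emph{$p$-toral} if it is an extension of a finite $p$-group by a torus. A $p$-toral subgroup $P\subseteq H$ is \emph{$p$-stubborn} if $N_H(P)/P$ is finite and has no nontrivial normal $p$-subgroup.

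\begin{definition}\label{def:balanced}
A \emph{cuspidal pair} $(L,P)$ at $p$ consists of a Levi subgroup $L\subseteq G$ and a $p$-stubborn subgroup $P$ of $L$ such that $P^0=Z(L)^0$. A $G$-space $Y$ is \emph{balanced at $p$} if $Y^L\to Y^P$ is a mod $p$ homology isomorphism for every cuspidal pair.
\end{definition}

In $U(n)$, the cuspidal pairs are $\bigl(\prod U(p^{k_i}),\prod\Gamma_{k_i}\bigr)$, where $\Gamma_k\subset U(p^k)$ is the irreducible extension of $(\Z/p)^{2k}$ by the center that is studied in \cite{AL20}. Every invariant set of tuples in the Lie algebra $\g$ is balanced at all primes (Lemma~\ref{lem:tuples}). So is any set of tuples of $n\times n$ matrices that is closed under unitary conjugation, whether or not the matrices commute.

Our main result is a splitting principle for homotopy fixed points.

\begin{theorem}\label{thm:main}
\MainText
\end{theorem}

The map $BN\to BG$ need not be a mod $p$ homology isomorphism. So the conclusion fails for Eilenberg--Mac\,Lane spaces, and it cannot be proved one Postnikov stage at a time. For a finite $U(n)$-complex that is not balanced, the same proof expresses the difference between $\wh Y^{hG}$ and $\wh Y^{hN}$ in terms of the symplectic Tits buildings of \cite{AL20} (Corollary~\ref{cor:tower}).

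\begin{corollary}\label{cor:transfer}
Let $Y$ be a finite $G$-complex that is balanced at every prime, and suppose that $Y$ and $Y^T$ are simply connected. The following are equivalent.
\begin{enumerate}
\item Every principal $G$-bundle over a finite complex has a $Y$-section.
\item Every principal $G$-bundle has a $Y$-section.
\item Every principal $W$-bundle has a $Y^T$-section.
\item For every prime $p$, the space $(\wh{Y^T})^{hW}$ is nonempty.
\end{enumerate}
\end{corollary}

For $U(n)$, this reduces problems about endomorphisms of vector bundles to problems about functions on $n$-sheeted coverings. We solve several of them. Let $s_p(n)$ be the sum of the base $p$ digits of $n$. Put $\epsilon_p(n)=1$ if one of these digits exceeds $1$, and $\epsilon_p(n)=0$ otherwise. Define
\[
d(n)=\min_{p\text{ prime}} s_p(n),\qquad
h(n)=\min_{p\text{ prime}}\bigl(s_p(n)-\epsilon_p(n)\bigr).
\]

\begin{theorem}\label{thm:eigen}
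Let $n,r\geq1$.
\begin{enumerate}
\item Every complex vector bundle of rank $n$ has an endomorphism with at least $r$ distinct eigenvalues at each point if and only if $r\leq d(n)$.
\item Every Hermitian vector bundle of rank $n$ has a Hermitian endomorphism with at least $r$ distinct eigenvalues at each point if and only if $r\leq h(n)$.
\end{enumerate}
\end{theorem}

Commuting Hermitian matrices determine a decomposition of $\C^n$ into joint eigenspaces. Its \emph{type} is the partition of the integer $n$ given by their dimensions. Let $\lambda_p(n)$ be the partition of $n$ into $s_p(n)$ powers of $p$.

\begin{theorem}\label{thm:types}
Let $m\geq10$, and let $\Fc$ be a set of partitions of $n$ that is closed under refinement. Every Hermitian vector bundle of rank $n$ has $m$ commuting Hermitian endomorphisms whose type lies in $\Fc$ at each point if and only if $\lambda_p(n)\in\Fc$ for every prime~$p$.
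\end{theorem}

\begin{remark}\label{rem:strong}
In both theorems, the existence statements hold for all bundles of $n\times n$ matrix algebras, with structure group $PU(n)$. When the condition fails, there is a counterexample that is a vector bundle over a finite complex. For $r\leq h(n)$ we construct $r$ nowhere zero positive sections with pairwise zero products. Consequently every unital $n$-homogeneous $C^*$-algebra has $r$ orthogonal full positive elements if and only if $r\leq h(n)$. Pairs of such elements are considered in \cite{KR}.
\end{remark}

\begin{corollary}\label{cor:adjoint}
Suppose that $\g$ is simple. The adjoint bundle of every principal $G$-bundle has a nowhere zero section if and only if $G$ has type $A_{n-1}$ and $n$ is neither a prime power nor twice a prime power.
\end{corollary}

\begin{proof}
For these $n$ we have $h(n)\geq2$. Apply Theorem~\ref{thm:eigen}(2) to the associated bundle of matrix algebras, and take the traceless part.

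Conversely, suppose the sections always exist. By Lemma~\ref{lem:necessary} below, for each $p$-subgroup $Q\subseteq W$ the unit sphere of $\mathfrak t^Q$ has a component preserved by $N_W(Q)$. In type $A_{n-1}$ this fails for a Sylow $p$-subgroup when $n=p^k$ or $2p^k$. In every other type there is a $Q$ with $\mathfrak t^Q=0$. Take the even sign changes in type $D$, the subgroup $(\Z/3)^3\subset W(A_2^3)$ in type $E_6$, and $\{\pm1\}$ in the remaining types.
\end{proof}

Two lines of earlier work are close to these applications. Jackowski and Oliver \cite{JO} showed that trivial summands of a complex vector bundle over $BG$ are detected on maximal $p$-toral subgroups; see also \cite{LZ}. That result gives $d(n)$ linearly independent sections of $\End(E)$, but no control over their eigenvalues. For coverings, the existence statements with $r=2$ over compact bases are due to Avvakumov, Karasev and Skopenkov \cite{AKS} for complex functions, and to Avvakumov and Kudrya \cite{AK} for real ones. They use equivariant self-maps of spheres of degree zero.

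We do not know the best value of $m$ in Theorem~\ref{thm:types}. The branching conjecture of \cite{AL20} is neither used nor addressed here.

\bigskip
\noindent\emph{Organization of the paper}\\
\indent Section~\ref{sec:background} assembles the facts we need about homotopy fixed points and $\Lc_G$. Theorem~\ref{thm:main} and Corollary~\ref{cor:transfer} are proved in Section~\ref{sec:G}. In Section~\ref{sec:sym} we construct homotopy fixed points for $\Sigma_n$, and in Section~\ref{sec:bundles} we deduce Theorems~\ref{thm:eigen} and~\ref{thm:types}. Section~\ref{sec:question} contains examples and an open question.

Subgroups are closed, $H^0$ is the identity component of $H$, and base spaces of bundles are paracompact Hausdorff. A \emph{finite $H$-complex} is a space with the equivariant homotopy type of a finite $H$-CW complex. Compact smooth $H$-manifolds are examples \cite{Ill}, so finiteness is preserved by restriction to subgroups. Invariant semialgebraic subsets of representations are also examples, since they deformation retract equivariantly onto finite $H$-CW complexes \cite{PS}.

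\section{Background on homotopy fixed points and $\Lc_G$}\label{sec:background}

Let $H$ be a compact Lie group. We regard an $H$-space also as a homotopy coherent diagram on $BH$, so that homotopy functors can be applied to it. For such a diagram $F$ we have $\Map(H/K,F)^{hH}\simeq F^{hK}$, and $F^{hH}\simeq(F^{hK})^{hH/K}$ when $K$ is normal.

A \emph{mod $p$ equivalence} is a map inducing an isomorphism on $H_*(-;\Fp)$. Completion preserves the set of components and turns mod $p$ equivalences into equivalences. Further, $\Map(-,\wh Y)$ inverts mod $p$ equivalences \cite{BK}. Hence $\Map(-,\wh Y)^{hH}$ inverts those that are $H$-maps.

\begin{lemma}\label{lem:sullivan}
If $P$ is $p$-toral and $Y$ is a finite $P$-complex, then the natural map $\wh{Y^P}\to\wh Y^{hP}$ is an equivalence.
\end{lemma}

\begin{proof}
For finite $P$ this is the generalized Sullivan conjecture \cite{Car,Lan}. The extension to $p$-toral groups is standard. Choose an increasing sequence of finite $p$-subgroups $P_i$ whose union $P_\infty$ contains the $p$-power torsion of $P^0$ and maps onto $\pi_0P$. The homotopy fiber of $BP_\infty\to BP$ is a product of copies of $K(\Z[1/p],1)$, which is mod $p$ acyclic. Therefore $\wh Y^{hP}\simeq\holim_i\wh Y^{hP_i}$. On each orbit, the fixed sets of the $P_i$ form a decreasing sequence of closed submanifolds. Since $P_\infty$ is dense, $Y^{P_i}=Y^P$ for large~$i$.
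\end{proof}

Let $\Theta_tY$ be the $t$-th Postnikov section of the $t$-th stage of the Bousfield--Kan tower, so that $\wh Y\simeq\holim_t\Theta_tY$. If $Y$ is a finite complex, then $\Theta_tY$ has finitely many components, its homotopy groups are finite $p$-groups, and it is at least as highly connected as $Y$ \cite[Chapter I]{BK}.

\begin{lemma}\label{lem:compact}
Let $Y$ be a finite $H$-complex. If $(\Theta_tY)^{hH}$ is nonempty for all $t$, then $\wh Y^{hH}$ is nonempty.
\end{lemma}

\begin{proof}
Since $BH$ has a model with finite skeleta, each $\pi_0\bigl((\Theta_tY)^{hH}\bigr)$ is finite. The inverse limit of these sets is therefore nonempty, and $\pi_0$ of the homotopy limit maps onto it.
\end{proof}

\begin{lemma}\label{lem:necessary}
Let $Y$ be a finite $G$-complex, and suppose that every principal $G$-bundle over a finite complex has a $Y$-section. Then $(\wh{Y^T})^{hW}$ is nonempty for every $p$. For each $p$-subgroup $Q\subseteq W$, some component of $(Y^T)^Q$ is preserved by $N_W(Q)$.
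\end{lemma}

\begin{proof}
A $Y$-section over the $(t+1)$-skeleton of $BG$ gives a $\Theta_tY$-section there, and the latter extends over $BG$. So $\wh Y^{hG}$ is nonempty by Lemma~\ref{lem:compact}. It maps to $\wh Y^{hN}$, which is $(\wh{Y^T})^{hW}$ by Lemma~\ref{lem:sullivan}. For the last statement, restrict to $N_W(Q)$ and apply Lemma~\ref{lem:sullivan} to~$Q$.
\end{proof}

Next we recall approximations of $H$-spaces \cite{Elm,AD01}. Let $\Ec$ be a set of subgroups of $H$ that is closed under conjugation. An $H$-space $A$ receives a natural map $A_\Ec\to A$ from an $H$-CW complex with isotropy groups in $\Ec$, inducing weak equivalences on $P$-fixed points for all $P\in\Ec$. These properties characterize~$A_\Ec$.

Both $A_\Ec$ and $A_\Ec/H$ are homotopy coends of the diagram $H/P\mapsto A^P$ over the orbit category of~$\Ec$. So both preserve homotopy colimits. Both also take a map that is a mod $p$ equivalence on all $P$-fixed sets, $P\in\Ec$, to a mod $p$ equivalence.

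We use the following theorem of Jackowski, McClure and Oliver \cite[Theorem 2.14]{JMO}: every compact Lie group $K$ acts on a finite-dimensional mod $p$ acyclic $K$-CW complex $X_K$ with finitely many orbit types, all of whose isotropy groups are $p$-stubborn in~$K$. Smith theory, applied to the groups $P_i$ above, shows that $X_K^P$ is mod $p$ acyclic for every $p$-toral $P\subseteq K$. The orbit space $X_K/K$ is mod $p$ acyclic by Oliver's solution of the Conner conjecture \cite{Oli76}.

\begin{lemma}\label{lem:approx}
Let $A$ be an $H$-CW complex. Suppose that $\Ec$ consists of $p$-toral subgroups, and contains the $p$-stubborn subgroups of every isotropy group of~$A$. Then $A_\Ec\to A$ and $A_\Ec/H\to A/H$ are mod $p$ equivalences.
\end{lemma}

\begin{proof}
By induction over cells, we may assume $A=H/K$. Let $A'=H\times_KX_K$, which has isotropy groups in~$\Ec$. For $P\in\Ec$, the map $(A')^P\to A^P$ is a bundle with mod $p$ acyclic fibers. So $A'\simeq A'_\Ec\to A_\Ec$ is a mod $p$ equivalence, and so is the induced map of orbit spaces. The same is true of the composite $A'\to A$, because $X_K$ and $X_K/K$ are mod $p$ acyclic.
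\end{proof}

We turn to $\Lc_G$. Every chain of Levi subgroups is conjugate to one whose members contain $T$, and there are finitely many such chains. We topologize the chains of each length as a disjoint union of orbits, so that $\Lc_G$ is a finite $G$-CW complex. A Levi subgroup $L$ satisfies $L=C_G(Z(L)^0)$ and $N_G(L)^0=L$. The Levi subgroups of $L$ are exactly the Levi subgroups of $G$ contained in~$L$.

\begin{lemma}\label{lem:L}
Suppose that $G\neq T$.
\begin{enumerate}
\item If $P$ is a $p$-stubborn subgroup of an isotropy group of $\Lc_G$, then $P^0$ properly contains $Z(G)^0$.
\item If $P\subseteq G$ is $p$-toral and $P^0$ is not central, then $(\Lc_G)^P$ is contractible.
\item The orbit space $\Lc_G/G$ is contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
A $p$-stubborn subgroup contains every normal torus of the ambient group \cite{JMO}. The stabilizer of a chain with least member $L$ has $Z(L)^0$ as a normal torus. This proves (1).

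For (2), note that $M=C_G(P^0)$ is a proper Levi subgroup normalized by~$P$. If $P$ normalizes a Levi subgroup $L$, then $P^0\subseteq L$. So $P^0Z(L)^0$ is a torus, and its centralizer is $L\cap M$. The inclusions $L\supseteq L\cap M\subseteq M$ contract the fixed poset. They are continuous because they commute with $C_G(P)^0$, whose orbits are the components of the spaces of $P$-fixed chains (compare \cite[Lemma 2.3]{AL20}).

For (3), the isotropy groups have maximal rank, so each orbit meets $(\Lc_G)^T$ in a single $W$-orbit. Thus $\Lc_G/G=(\Lc_G)^T/W$. The space $(\Lc_G)^T$ is a cone whose vertex $T$ is fixed by~$W$.
\end{proof}

\begin{lemma}\label{lem:tuples}
Every $G$-invariant subset of $\g^m\times\R^k$, with trivial action on $\R^k$, is balanced at all primes.
\end{lemma}

\begin{proof}
Let $(L,P)$ be a cuspidal pair. Since $P\supseteq Z(L)^0$, we have $C_G(P)\subseteq L$. Since $N_L(P)/P$ is finite, $C_G(P)^0\subseteq P^0=Z(L)^0$. Hence $\g^P=\g^L$.
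\end{proof}

\section{Homotopy fixed points of $G$ and $N$}\label{sec:G}

The goal of this section is our main result.

\begin{MainAgain}
\MainText
\end{MainAgain}

The smallest case already shows the mechanism, and the need for a hypothesis.

\begin{example}\label{ex:SO3}
Let $G=SO(3)$ and $p=2$. Then $\Lc_G=G/N=\R P^2$. The only cuspidal pair with $L\neq T$, up to conjugacy, is $(G,V)$, where $V$ is the Klein four-group. The group $N_G(V)/V=\Sigma_3$ permutes the three points of $(\Lc_G)^V$ transitively. Proposition~\ref{prop:acyclic} below gives a homotopy pullback
\[
\begin{CD}
\wh Y^{hG}@>>>(\wh{Y^V})^{h\Sigma_3}\\
@VVV@VVV\\
\wh Y^{hN}@>>>(\wh{Y^V})^{h\Sigma_2}.
\end{CD}
\]
If $Y^V=Y^G$, then $\Sigma_3$ acts trivially on $Y^V$. The right-hand map is then an equivalence, because $B\Sigma_2\to B\Sigma_3$ is a mod $2$ equivalence. By contrast, for $Y=\R P^2$ the space $\wh Y^{hN}$ is nonempty and $\wh Y^{hG}$ is empty.
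\end{example}

In general, we pass from $N$ to $G$ by adding one class of Levi subgroups at a time. Each step attaches a cone on a decomposition space, and we replace that space by the part of it that is seen by cuspidal pairs.

\begin{lemma}\label{lem:filtration}
For any space $F$ with an action of $G$, the map $F^{hG}\to F^{hN}$ is a composite of maps indexed by the conjugacy classes of Levi subgroups $L\neq T$. The map indexed by $L$ is a homotopy base change of
\begin{equation}\label{eq:step}
F^{hH}\longrightarrow\Map(\Lc_L,F)^{hH},\qquad H=N_G(L).
\end{equation}
\end{lemma}

\begin{proof}
List the classes as $T=L_0,L_1,\dots,L_q=G$, in order of nondecreasing dimension. Let $A_i$ be the nerve of the poset of conjugates of $L_0,\dots,L_i$. Then $A_0=G/N$, and $A_q$ is a cone. A chain in $A_i$ that is not in $A_{i-1}$ has a conjugate of $L=L_i$ as its greatest member. So $A_i$ is obtained from $A_{i-1}$ by attaching $G\times_H\Cone(\Lc_L)$ along $G\times_H\Lc_L$. Now apply $\Map(-,F)^{hG}$.
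\end{proof}

Fix $L\neq T$ and $H=N_G(L)$, and write $\Lc=\Lc_L$. Let $\Dc$ be the set of subgroups $P$ for which $(L,P)$ is cuspidal. It is closed under conjugation by~$H$. Define the $H$-space $X$ to be the homotopy pushout of
\[
\Lc\longleftarrow\Lc_\Dc\longrightarrow *_\Dc .
\]
Approximation by subgroups of $L$ commutes with restriction from $H$ to $L$, because $L$ is normal and of finite index in~$H$.

\begin{proposition}\label{prop:acyclic}
The space $X$ is mod $p$ acyclic, and $\Lc_\Dc/L\to *_\Dc/L$ is a mod $p$ equivalence.
\end{proposition}

\begin{proof}
We work with $L$-spaces. Let $\Ec$ consist of $\Dc$ together with all $p$-toral $P\subseteq L$ such that $P^0$ properly contains $Z(L)^0$. Then $\Ec$ contains all $p$-stubborn subgroups of~$L$. By Lemma~\ref{lem:L}(1), it also contains those of every isotropy group of~$\Lc$. So Lemma~\ref{lem:approx} applies to both $*$ and~$\Lc$.

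Let $X'$ be the homotopy pushout of $\Lc_\Ec\leftarrow\Lc_\Dc\to *_\Dc$. Its isotropy groups lie in~$\Ec$. If $P\in\Dc$, then the left-hand map is an equivalence on $P$-fixed points, so $(X')^P$ is contractible. If $P\in\Ec\setminus\Dc$, then $P$ has larger dimension than the members of $\Dc$, and it has no fixed points on $\Lc_\Dc$ or~$*_\Dc$. In that case $(X')^P\simeq\Lc^P$, which is contractible by Lemma~\ref{lem:L}(2). Hence $X'\simeq *_\Ec$.

By Lemma~\ref{lem:approx}, the spaces $X'$ and $X'/L$ are mod $p$ acyclic, and $X'\to X$ and $X'/L\to X/L$ are mod $p$ equivalences. Thus $X$ and $X/L$ are mod $p$ acyclic. Since $\Lc/L$ is contractible by Lemma~\ref{lem:L}(3), the pair $(X/L,\Lc/L)$ has no mod $p$ homology. The second assertion follows by excision.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $(\wh{Y^T})^{hW}\to\wh Y^{hN}$ is an equivalence by Lemma~\ref{lem:sullivan}. To prove (1), it remains to show that each map \eqref{eq:step} is an equivalence for $F=\wh Y$.

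Since $X$ is mod $p$ acyclic, $\wh Y^{hH}\simeq\Map(X,\wh Y)^{hH}$. Therefore \eqref{eq:step} is a homotopy base change of
\begin{equation}\label{eq:cusp}
\Map(*_\Dc,\wh Y)^{hH}\longrightarrow\Map(\Lc_\Dc,\wh Y)^{hH}.
\end{equation}
It suffices to prove that \eqref{eq:cusp} is an equivalence with $L$ in place of $H$, because we can then take homotopy fixed points for $H/L$.

For any $L$-CW complex $A$ there is a natural map
\[
\Map(A/L,\wh{Y^L})\longrightarrow\Map(A,\wh Y)^{hL}.
\]
When $A=L/P$ with $P\in\Dc$, this is the composite $\wh{Y^L}\to\wh{Y^P}\to\wh Y^{hP}$. The first map is an equivalence because $Y$ is balanced, and the second by Lemma~\ref{lem:sullivan}. So the natural map is an equivalence whenever $A$ has isotropy groups in~$\Dc$. The map we must study is thereby identified with
\[
\Map(*_\Dc/L,\wh{Y^L})\longrightarrow\Map(\Lc_\Dc/L,\wh{Y^L}),
\]
and this is an equivalence by Proposition~\ref{prop:acyclic}.

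For (2), use the arithmetic square \cite[Chapter VI]{BK}, a natural homotopy pullback
\begin{equation}\label{eq:arith}
\begin{CD}
Y@>>>\prod_pY^\wedge_p\\
@VVV@VVV\\
Y_\Q@>>>\bigl(\prod_pY^\wedge_p\bigr)_\Q .
\end{CD}
\end{equation}
The map $F^{hG}\to F^{hN}\simeq\Map(G/N,F)^{hG}$ is an equivalence for the upper right corner by~(1). It is an equivalence for the two lower corners because $G/N$ is rationally acyclic. Hence it is an equivalence for~$Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
Clearly (2) implies (1), and (1) implies (4) by Lemma~\ref{lem:necessary}. Assume (4), and apply $(-)^{hW}$ to the square \eqref{eq:arith} for~$Y^T$. The lower corners are simply connected rational spaces and $W$ is finite, so their homotopy fixed point spaces are nonempty and connected. It follows that $(Y^T)^{hW}$ is nonempty, which is~(3). Finally, (3) gives a point of $Y^{hN}$, and then Theorem~\ref{thm:main}(2) gives~(2).
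\end{proof}

For unitary groups we can make \eqref{eq:cusp} explicit without assuming that $Y$ is balanced. Let $\mathcal T_k$ be the Tits building of $Sp_{2k}(\Fp)$, with $\mathcal T_0=\emptyset$.

\begin{corollary}\label{cor:tower}
Let $Y$ be any finite $U(n)$-complex. The map $\wh Y^{hU(n)}\to(\wh{Y^T})^{h\Sigma_n}$ is a composite of maps indexed by the partitions $n=p^{k_1}+\dots+p^{k_\ell}$ with some $k_i>0$. The map indexed by such a partition is a homotopy base change of
\[
(\wh{Y^\Gamma})^{hW_\Gamma}\longrightarrow
\Map(\mathcal T_{k_1}*\dots*\mathcal T_{k_\ell},\wh{Y^\Gamma})^{hW_\Gamma},
\]
where $\Gamma=\prod\Gamma_{k_i}$ and $W_\Gamma=N_{U(n)}(\Gamma)/\Gamma$.
\end{corollary}

\begin{proof}
Let $L=\prod U(n_i)$. Its $p$-stubborn subgroups are products of $p$-stubborn subgroups of the factors \cite{JMO}. By Oliver's classification \cite{Oli94}, $\Dc$ is empty unless each $n_i$ is a power $p^{k_i}$, and then $\Dc$ is the conjugacy class of~$\Gamma$. In the latter case
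\[
A_\Dc\simeq H\times_{N_H(\Gamma)}(EW_\Gamma\times A^\Gamma)
\]
for every $H$-space $A$, and $N_H(\Gamma)=N_{U(n)}(\Gamma)$. The space $(\Lc_L)^\Gamma$ is the join of the spaces $(\Lc_{p^{k_i}})^{\Gamma_{k_i}}$, and these are the $\mathcal T_{k_i}$ by \cite[Theorem 1.2]{AL20}. Substitute in \eqref{eq:cusp} and use Lemma~\ref{lem:sullivan}.
\end{proof}

For $L=U(n)$, the acyclicity of $X$ is essentially the mod $p$ description of $\Lc_n$ in \cite{Aro02,AL07}. The second assertion of Proposition~\ref{prop:acyclic} is what allows us to discard the cuspidal terms when the coefficients are nonabelian.

\section{Homotopy fixed points of $\Sigma_n$}\label{sec:sym}

Fix a prime $p$, and let $s=s_p(n)$. A \emph{$p$-partition} is a partition $\mu$ of $\{1,\dots,n\}$ whose blocks have $p$-power size. Write $\ell(\mu)$ for the number of blocks. By repeatedly merging $p$ blocks of equal size, we see that $\mu$ refines a partition of type $\lambda_p(n)$. In particular $\ell(\mu)\geq s$.

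Let $\Sigma_\mu$ be the Young subgroup of $\mu$, and write $Z^\mu$ for its fixed points on a $\Sigma_n$-space~$Z$. The group $W_\mu=N_{\Sigma_n}(\Sigma_\mu)/\Sigma_\mu$ consists of all size-preserving permutations of the blocks. It acts on the poset $K_\mu$ of $p$-partitions strictly coarser than~$\mu$.

\begin{lemma}\label{lem:extend}
Let $Z$ be a $\Sigma_n$-space and let $\Theta$ be a homotopy functor of spaces. Suppose that for every $p$-partition $\mu$, the map
\begin{equation}\label{eq:extend}
\Theta(Z^\mu)^{hW_\mu}\longrightarrow\Map\bigl(K_\mu,\Theta(Z^\mu)\bigr)^{hW_\mu}
\end{equation}
is surjective on components. Then $\Theta(Z)^{h\Sigma_n}$ is nonempty.
\end{lemma}

\begin{proof}
Let $\Oc_\ell$ be the category of orbits $\Sigma_n/\Sigma_\mu$ with $\ell(\mu)\leq\ell$. Let $\Phi_\ell$ be the homotopy limit of the presheaf $\Theta(Z^\mu)$ on~$\Oc_\ell$. Then $\Phi_{s-1}$ is a point, and restriction to the free orbit maps $\Phi_n$ to $\Theta(Z)^{h\Sigma_n}$.

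Left Kan extend the terminal presheaf from $\Oc_{\ell-1}$ to~$\Oc_\ell$. At a partition $\mu$ with $\ell$ blocks, the result has value~$K_\mu$. Morphisms that are not invertible lower the number of blocks. So the terminal presheaf on $\Oc_\ell$ is obtained from this extension by a homotopy pushout along the maps of $W_\mu$-spaces $K_\mu\to *$, one for each orbit of such~$\mu$. Hence $\Phi_\ell\to\Phi_{\ell-1}$ is a homotopy base change of a product of maps \eqref{eq:extend}, and every $\Phi_\ell$ is nonempty.
\end{proof}

The obstructions to lifting along \eqref{eq:extend} lie in the groups
\[
H^t(\mu;M)=H^t\bigl(BW_\mu,(K_\mu)_{hW_\mu};M\bigr).
\]

\begin{lemma}\label{lem:projective}
The complex $C_*(\Cone K_\mu,K_\mu;\Z_p)$ is equivariantly chain homotopy equivalent to a complex of finitely generated projective $\Z_pW_\mu$-modules in degrees $0,\dots,\ell(\mu)-s$. In particular, $H^t(\mu;M)=0$ for every $\Z_pW_\mu$-module $M$ and all $t>\ell(\mu)-s$.
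\end{lemma}

\begin{proof}
The dimension of $K_\mu$ is at most $\ell(\mu)-s-1$. Let $Q\subseteq W_\mu$ be a nontrivial $p$-subgroup. For a $Q$-invariant $\nu\geq\mu$, let $\nu/Q$ be obtained by merging the blocks in each $Q$-orbit. This is again a $p$-partition, and $\mu/Q\neq\mu$. The relations $\nu\leq\nu/Q\geq\mu/Q$ contract~$K_\mu^Q$.

A theorem of Webb \cite[Theorem 2.7.1]{Web} says that if all nontrivial $p$-subgroups have contractible fixed sets on a finite poset, then its augmented chain complex over $\Z_p$ is the sum of a complex of projectives and a split acyclic complex. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:connectivity}
Let $Z$ be a finite $\Sigma_n$-complex. Suppose that for every $p$-partition $\mu$, the space $Z^\mu$ is nonempty and $(\ell(\mu)-s-1)$-connected. If $\epsilon_p(n)=1$, suppose also that all the $Z^\mu$ are connected. Then $\wh Z^{h\Sigma_n}$ is nonempty.
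\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compact}, it suffices to verify the hypothesis of Lemma~\ref{lem:extend} for each~$\Theta_t$. If $Z^\mu$ is disconnected, then $\ell(\mu)=s$ and $\epsilon_p(n)=0$. In that case $W_\mu$ is trivial and $K_\mu$ is empty, and there is nothing to prove.

Otherwise, refine the Postnikov tower of $\Theta_t(Z^\mu)$ by the derived series of its fundamental group. The fibers are spaces $K(M,j)$, where $M$ is a finite abelian $p$-group and $j\geq\max(1,\ell(\mu)-s)$. The obstruction at such a stage lies in $H^{j+1}(\mu;M)$ for some action on $M$, and this group vanishes by Lemma~\ref{lem:projective}.
\end{proof}

Connectivity will be enough for Theorem~\ref{thm:eigen}. For Theorem~\ref{thm:types} the connectivity of $Z^\mu$ can be bounded while $\ell(\mu)-s$ is large, so we need a finer vanishing result. The idea is that a homotopy class of small dimension involves only a few blocks.

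Fix $\mu$, let $B$ be its set of blocks, and put $\Pi=W_\mu$. We say that a finitely generated $\Z\Pi$-module or $\Z_p\Pi$-module has \emph{degree at most $u$} if each of its simple subquotients of characteristic $p$ is a subquotient of a permutation module $\Fp[B^v]$ with $v\leq u$. Here $u\geq0$ is a real number.

This condition is closed under subquotients and extensions. For $\Fp\Pi$-modules it is closed under duals, and degree is subadditive under tensor products. It holds if the module is spanned by elements each of which is fixed by the pointwise stabilizer of some set of at most $u$ blocks.

\begin{lemma}\label{lem:vanishing}
If a finitely generated $\Z_p\Pi$-module $M$ has degree at most $u$, then $H^t(\mu;M)=0$ for $t>4u$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:projective}, $H^t(\mu;M)=\lim_k H^t(\mu;M/p^k)$. So we may assume that $M$ is a subquotient of $\Fp[B^v]$ with $v\leq u$.

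\smallskip\noindent\emph{Step 1: norms.}
The use of norms here follows the treatment of higher limits in \cite{Gro}. For $J\subseteq\Pi$, let $\Norm_J$ be the sum of the elements of~$J$. Given more than $u$ disjoint $p$-cycles, each element of $B^v$ is fixed by one of them. Hence $\Norm_JM=0$ whenever $J$ contains more than $u$ disjoint $p$-cycles.

Consider the additive functor that takes a $\Z_p\Pi$-module $C$ to the image of the trace $\Hom(C,M)\to\Hom_\Pi(C,M)$. On projectives it agrees with $\Hom_\Pi(-,M)$, and its value on $\Z_p[\Pi/J]$ is $\Norm_JM$. By Lemma~\ref{lem:projective}, $H^*(\mu;M)$ is therefore the Bredon cohomology of the pair $(\Cone K_\mu,K_\mu)$ with coefficients $\Pi/J\mapsto\Norm_JM$.

\smallskip\noindent\emph{Step 2: nested sets.}
The \emph{weight} of a subset of $B$ is the sum of the sizes of its blocks. Call $D\subseteq B$ \emph{admissible} if it has at least two elements and its weight is a power of~$p$. A \emph{nest} is a set of admissible subsets, any two of which are disjoint or comparable. The nonempty nests are the simplices of a complex~$\Delta$.

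Merging the blocks in each maximal member of a nest defines a map from the face poset of $\Delta$ to~$K_\mu$. The preimage of $(K_\mu)_{\leq\nu}$ contracts equivariantly, by adjoining the admissible sets that are merged in~$\nu$. By the equivariant form of Quillen's fiber lemma \cite{TW}, the map is a $\Pi$-homotopy equivalence. We may thus replace $K_\mu$ by~$\Delta$.

Let $\sigma$ be a nest and $D\in\sigma$. The \emph{children} of $D$ are the maximal members of $\sigma$ properly contained in~$D$. The \emph{loose} elements of $D$ are those that lie in no child. Call $D$ \emph{rich} if it has $p$ loose elements of equal weight. Every minimal member is rich, since the least weight in it occurs with multiplicity divisible by~$p$. Call $D$ \emph{active} if it is rich or has at least two children, and \emph{idle} otherwise.

Suppose that $D$ is idle, of weight $p^b$, with child $D'$ of weight~$p^a$. By uniqueness of base $p$ expansions, $D$ has exactly $p-1$ loose elements of each weight $p^a,\dots,p^{b-1}$. So for each $a<c<b$ there is a unique admissible set of weight $p^c$ between $D'$ and~$D$.

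Form $\sigma^+$ by inserting all these intermediate sets, for all idle members of~$\sigma$. Form $\sigma^-$ by deleting the idle members that have an idle parent. The nonempty nests are partitioned into the intervals $[\sigma^-,\sigma^+]$.

\smallskip\noindent\emph{Step 3: a filtration.}
Assign to $\sigma$ the triple
\[
\kappa(\sigma)=\Bigl(\#\{\text{active }D\},\ -\!\!\sum_{D\text{ active}}\!\!\text{weight}(D),\ \sum_{D\in\sigma^-}\text{weight}(D)\Bigr),
\]
ordered lexicographically. It is constant on intervals. Deleting a member $D$ can change the status only of its parent. An active parent stays active, and an idle parent becomes active exactly when $D$ is active. There are four cases.
\begin{itemize}
\item If $D$ is idle with an idle parent, we stay in the same interval.
\item If $D$ is idle without an idle parent, only the third coordinate changes, and it decreases.
\item If $D$ is active with an idle parent, the first coordinate is unchanged and the second decreases.
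\item If $D$ is active without an idle parent, the first coordinate decreases.
\end{itemize}
So $\kappa$ filters $\Delta$ by invariant subcomplexes, and each step attaches simplices $\sigma^+$ along their faces that do not contain~$\sigma^-$.

If $\sigma^-\neq\sigma^+$, then $\sigma^+$ deformation retracts equivariantly onto the union of those faces. Such intervals contribute nothing to Bredon cohomology. The other intervals are single nests $\sigma=\sigma^-=\sigma^+$. The cone on such a nest contributes only in degrees at most~$|\sigma|$.

Suppose that such a $\sigma$ has $q$ rich members. It has at most $q$ minimal members, and so fewer than $q$ members with two or more children. Each idle member has an active child. Hence $|\sigma|\leq 2(2q-1)<4q$. The rich members supply $q$ disjoint $p$-cycles that fix the simplex $\sigma$ pointwise. By Step~1, the contribution of $\sigma$ is zero unless $q\leq u$. The cone point contributes only in degree $0$, and the lemma follows.
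\end{proof}

\begin{proposition}\label{prop:ten}
Let $\Fc$ be closed under refinement and contain $\lambda_p(n)$. Let $Z\subseteq(\R^{10})^n$ be the set of points for which the partition of $\{1,\dots,n\}$ by equal coordinates has type in~$\Fc$. Then $\wh Z^{h\Sigma_n}$ is nonempty.
\end{proposition}

\begin{proof}
Fix a $p$-partition $\mu$ and put $F=Z^\mu\subseteq(\R^{10})^B$. The type of $\mu$ lies in $\Fc$, so $F$ is the complement of finitely many linear subspaces of codimension at least~$10$. Thus $F$ is simply connected and of finite type. We claim that $\pi_jF$ has degree at most $(j-1)/4$.

We first bound homology. The space $F$ is an open union of strata $\Conf_\nu$, where $\nu$ is a partition of $B$ and $\Conf_\nu$ is the space of configurations of its parts in~$\R^{10}$. If $\nu$ has $|B|-c$ parts, the stratum has codimension $10c$. Its normal bundle is canonically oriented, since $\R^{10}=\C^5$. Filtering by $c$, we see that $H^i(F;\Fp)$ is built from subquotients of the modules
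\[
\bigoplus_{\nu}H^{i-10c}(\Conf_\nu;\Fp).
\]
The ring $H^*(\Conf_\nu)$ is generated by classes of dimension $9$ pulled back from pairs of parts \cite{Coh}. A product of $e$ generators contributes in dimension $i=10c+9e$.

This product is fixed by every element of $\Pi$ that fixes the elements of the non-singleton parts of $\nu$ and the singleton parts that occur in the product. There are at most $2c+2e\leq2i/9$ such elements of~$B$. Therefore $\widetilde H_i(F;\Fp)$ vanishes for $i<9$, and for $i\geq9$ it has degree at most $2i/9\leq(i-1)/4$.

Since $F$ is simply connected, $\Pi$ acts on it in the pointed homotopy category, and the Goodwillie tower of the identity converges at~$F$. The $w$-th layer is the infinite loop space of
\[
E_w=(\partial_w\wedge F^{\wedge w})_{h\Sigma_w},
\]
where $\partial_w$ is a finite wedge of spheres of dimension $1-w$ \cite{Goo,Joh,AM99}. By the homotopy orbit spectral sequence, $H_i(E_w;\Fp)$ is built from subquotients of sums of modules
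\[
\widetilde H_{i_1}(F;\Fp)\otimes\dots\otimes\widetilde H_{i_w}(F;\Fp),
\qquad \textstyle\sum_a(i_a-1)\leq i-1.
\]
So it has degree at most $(i-1)/4$. By the Atiyah--Hirzebruch spectral sequence, $\pi_jE_w$ has degree at most $(j-1)/4$. The claim follows.

Now $\pi_j\wh F=\pi_jF\otimes\Z_p$, and Lemma~\ref{lem:vanishing} gives $H^{j+1}(\mu;\pi_j\wh F)=0$ for all $j\geq2$. Lifting through the Postnikov tower of $\wh F$ shows that \eqref{eq:extend} is surjective on components when $\Theta$ is $p$-completion. Lemma~\ref{lem:extend} finishes the proof.
\end{proof}

\section{Endomorphisms of vector bundles}\label{sec:bundles}

We prove Theorems~\ref{thm:eigen} and~\ref{thm:types} in the form described in Remark~\ref{rem:strong}. All the existence statements come from the following lemma.

\begin{lemma}\label{lem:sections}
Let $Y$ be a semialgebraic set of commuting tuples of Hermitian $n\times n$ matrices, closed under unitary conjugation. Let $Z\subseteq Y$ be the subset of diagonal tuples. Suppose that $Z$ is simply connected, that every transposition has a fixed point in $Z$, and that $\wh Z^{h\Sigma_n}$ is nonempty for every prime. Then every principal $PU(n)$-bundle has a $Y$-section.
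\end{lemma}

\begin{proof}
Take $G=PU(n)$, so that $Z=Y^T$. By Lemma~\ref{lem:tuples} and Corollary~\ref{cor:transfer}, we only need to know that $Y$ is simply connected. Replace $Y$ by a deformation retract that is a finite $G$-CW complex.

The orbits are complex partial flag manifolds, which are simply connected. By van Kampen's theorem and induction over cells, $Y\to Y/G$ is an equivalence on fundamental groupoids. Also $Y/G=Z/\Sigma_n$. By Armstrong's theorem \cite{Arm}, $\pi_1(Z/\Sigma_n)$ is the quotient of $\Sigma_n$ by the subgroup generated by the elements with fixed points. This quotient is trivial.
\end{proof}

For the converse statements, we use a Sylow $p$-subgroup $S\subseteq\Sigma_n$. Its orbits on $\{1,\dots,n\}$ form a partition of type $\lambda_p(n)$. If $\epsilon_p(n)=1$, some element of $N_{\Sigma_n}(S)$ interchanges two orbits and preserves the others.

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
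The case $r=1$ is trivial. If $2\leq r\leq d(n)$, then $n\geq6$ and $r\leq s_2(n)\leq n-2$. Recall also that $h(n)\leq d(n)$.

Suppose that $2\leq r\leq d(n)$. Let $Y$ be the set of normal matrices with at least $r$ distinct eigenvalues, regarded as commuting pairs of Hermitian matrices. If a partition $\mu$ has $\ell\geq r$ blocks, then $Z^\mu$ is the complement in $\C^\ell$ of finitely many linear subspaces of dimension $r-1$. It is therefore $2(\ell-r)$-connected. Since $r\leq s_p(n)$ for all $p$, Proposition~\ref{prop:connectivity} applies at every prime. The cases $\ell=n$ and $\ell=n-1$ give the other hypotheses of Lemma~\ref{lem:sections}. This proves existence in~(1).

Suppose next that $2\leq r\leq h(n)$. Let $Y$ be the set of tuples $(a_1,\dots,a_r)$ of positive semidefinite matrices of trace one with $a_ia_j=0$ for $i\neq j$. If $\mu$ has $\ell\geq r$ blocks, then $Z^\mu$ is the space of $r$-tuples of points with disjoint supports in a simplex with $\ell$ vertices. This space is nonempty and $(\ell-r-1)$-connected (\cite{BSS}; see also \cite{BZ}). When $\epsilon_p(n)=1$ we have $r<s_p(n)$, so $Z^\mu$ is connected for every $p$-partition. Again Proposition~\ref{prop:connectivity} and Lemma~\ref{lem:sections} apply.

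We obtain $r$ nowhere zero positive sections with pairwise zero products. The Hermitian section $\sum_i i\,a_i/\|a_i\|$ has the eigenvalues $1,\dots,r$ at every point. This proves existence in~(2).

Conversely, suppose that an endomorphism $x$ has at least $r$ distinct eigenvalues everywhere. Then $1,x,\dots,x^{r-1}$ are pointwise linearly independent. Orthonormalizing them gives a $Y$-section, where $Y$ is the Stiefel manifold of orthonormal $r$-frames in $M_n(\C)$. If $x$ is Hermitian, we take frames in the real vector space of Hermitian matrices instead. The space $(Y^T)^S$ consists of the $r$-frames in $\C^{s_p(n)}$, respectively in $\R^{s_p(n)}$.

If such an $x$ exists for every bundle over a finite complex, Lemma~\ref{lem:necessary} for $G=U(n)$ gives $r\leq s_p(n)$. In the Hermitian case with $r=s_p(n)$, the space of frames has two components, distinguished by orientation. They are interchanged by $N_{\Sigma_n}(S)$ if $\epsilon_p(n)=1$. So in that case the same lemma gives $r\leq s_p(n)-\epsilon_p(n)$.
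\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Let $Y$ be the set of commuting $m$-tuples of Hermitian matrices whose type lies in~$\Fc$. If every bundle over a finite complex has a $Y$-section, then $(Y^T)^S$ is nonempty by Lemma~\ref{lem:necessary}. The type of a point of $(Y^T)^S$ is refined by $\lambda_p(n)$, so $\lambda_p(n)\in\Fc$.

For the converse, we may assume that $n\geq2$, and that $m=10$ by adding zero endomorphisms. Then $Z=Y^T$ is the space in Proposition~\ref{prop:ten}. It is simply connected, and $\wh Z^{h\Sigma_n}$ is nonempty for all~$p$. Every transposition has a fixed point, because $(2,1,\dots,1)$ refines $\lambda_2(n)$. Apply Lemma~\ref{lem:sections}.
\end{proof}

\section{Examples and a question}\label{sec:question}

We first check Theorem~\ref{thm:main} against a known computation.

\begin{example}
Let $G=U(n)$ act on $Y=U(n)$ by conjugation. Then $Y^{hG}$ is the loop space of $\Map(BG,BG)$ at the identity. The space $Y$ is balanced, and $Y^T=(S^1)^n$ with the permutation action. Theorem~\ref{thm:main} gives
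\[
\wh Y^{hG}\simeq\Map\bigl(B\Sigma_{n-1},\wh{S^1}\bigr)\simeq\wh{S^1}.
\]
This agrees with the theorem of \cite{JMO} that the identity component of $\Map(BG,BG)$ is mod $p$ equivalent to $BZ(G)$.
\end{example}

\begin{example}
We have $d(6)=2$ and $h(6)=1$. So every bundle of rank $6$ has a nowhere scalar endomorphism, but some have no nowhere scalar Hermitian one. In rank $12$ a Hermitian one always exists, since $h(12)=2$.

The partitions $\lambda_p(12)$ with two parts are $(8,4)$, $(9,3)$ and $(11,1)$. By Theorem~\ref{thm:types}, on every bundle of rank $12$ there are ten commuting Hermitian endomorphisms that avoid the types $(12)$, $(10,2)$, $(7,5)$ and $(6,6)$. More generally, in rank $n\geq2$ all joint eigenspaces can be given dimension at most the largest prime power not exceeding $n$, and no smaller bound is possible.

For fixed $r$, the integers $n\leq x$ that are sums of at most $r$ powers of a single prime number $O(x/\log x)$. To see this, count separately for $p\leq\sqrt x$ and $p>\sqrt x$. Hence $h(n)\geq r$ for all $n$ outside a set of density zero.
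\end{example}

\begin{question}
Does Theorem~\ref{thm:types} hold with $m=2$, that is, for a single normal endomorphism?
\end{question}

The example of rank $6$ shows that $m=1$ is not enough. The normal endomorphisms constructed for Theorem~\ref{thm:eigen}(1) give a positive answer when $\Fc$ consists of the partitions with at least $r$ parts. For general $\Fc$, Lemmas~\ref{lem:sections} and~\ref{lem:extend} still provide a route to a solution. But with $m=2$ the spaces $Z^\mu$ need not be simply connected, and the degree estimate in Proposition~\ref{prop:ten} is no longer available.

\end{document}
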